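\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb,fullpage}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\newcommand{\bF}{\mathbb F}
\newcommand{\bP}{\mathbb P}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\bE}{\mathbb E}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fo}{\mathfrak o}
\newcommand{\fp}{\mathfrak p}
\newcommand{\pair}[1]{\langle #1\rangle}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\Res}{Res}
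\DeclareMathOperator{\Ha}{Ha}
\DeclareMathOperator{\dep}{depth}
\DeclareMathOperator{\ex}{ex}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\dlog}{dlog}

\title[Large Hecke fields in characteristic two]{Large Hecke fields for the punctured projective line in characteristic two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the Hecke fields of cusp forms of squarefree level for $\mathrm{PGL}_2$ on $\bP^1_{\bF_q}$, where $q$ is a fixed power of $2$ and the number of punctures grows. These are the trace fields of rank 2 local systems with unipotent monodromy. We (1) bound their ramification at certain primes above $2$ from below, in terms of an explicit linear operator (Theorem~\ref{thm:ram}); and (2) deduce that in every large degree there are squarefree levels $\fn$ with a newform whose Hecke field has degree at least $|\fn|^{1/2-\epsilon}$ (Theorem~\ref{thm:main}). The Drinfeld modular Jacobian $J_0(\fn)$ then has an absolutely simple factor of at least that dimension.
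\end{abstract}

\maketitle

\section{Introduction}

This article gives a lower bound for the Galois orbits of cusp forms of squarefree level over $\bF_q(x)$, with $q$ even, that is a power of the level. Roughly speaking, we find levels at which one orbit is as large as the square root of the total number of forms.

The motivation comes from Kontsevich's example of the projective line minus four points \cite[Section 0.1]{Ko}, whose Hecke operators were determined by uit de Bos \cite{UdB}. Kontsevich's main question was how to describe the set of eigenforms together with its action of $\mathrm{Gal}(\overline\bQ/\bQ)$. His computations suggest that the orbits are typically as large as the Atkin--Lehner involutions allow. This is the function field version of Maeda's conjecture. At a squarefree level $\fn$ there are $|\fn|^{1+o(1)}$ newforms, where $|\fn|=q^{\deg\fn}$, and one expects Hecke fields of degree $|\fn|^{1-o(1)}$.

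The known bounds are much smaller. For weight 2 and level $N$ over $\bQ$, Serre \cite{Se} showed that the largest degree tends to infinity. Effective bounds, of size $\sqrt{\log\log N}$ or $\log\log N$, are in \cite{Roy,MS,LS,BPR}. Following Mazur, Billerey and Menares \cite{BM} obtain $\log N$ for a set of primes of positive density. Lipnowski and Schaeffer \cite{LS} obtain $N^{1/2-\epsilon}$ for many squarefree $N$, assuming conjectures on class numbers and on primitive roots. A character, or a high prime power in the level \cite{Br}, forces a large abelian subfield, but neither is available at squarefree level with trivial character. Over function fields, Lam \cite{Lam1,Lam2} proved finiteness theorems towards Maeda's conjecture for a fixed number of punctures. We prove the following theorem, in which $K_f$ denotes the Hecke field of $f$.

\begin{thm}\label{thm:main}
Let $q$ be a power of $2$ and let $0<\delta<\frac12$. As $r\to\infty$, there are at least $q^{(1-2\delta-o(1))r}$ monic squarefree $\fn\in\bF_q[x]$ of degree $r$ that are the level of a newform $f$ with trivial central character and
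\[
[K_f:\bQ]\ \ge\ |\fn|^{\delta}.
\]
More precisely, a prime of $K_f$ above $2$ has ramification index at least $|\fn|^\delta$. For these $\fn$, the Jacobian $J_0(\fn)$ has an absolutely simple factor of dimension at least $|\fn|^\delta$.
\end{thm}

\begin{cor}\label{cor:curves}
Let $Y$ be a smooth projective geometrically connected curve over a finite field of characteristic $2$. There are $c>0$ and reduced divisors $\Delta\subset Y$ of arbitrarily large degree such that $Y\setminus\Delta$ carries a geometrically irreducible rank 2 local system, with unipotent monodromy and determinant $\overline\bQ_\ell(-1)$, whose trace field has degree at least $e^{c\deg\Delta}$.
\end{cor}

As far as we know, these are the first unconditional power bounds at squarefree level and trivial character over a fixed global field. They do not settle Maeda's conjecture: the exponent is half the expected one, the levels have density zero, and the method needs characteristic $2$.

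The large degrees come from an explicit description of the Hecke eigenvalues modulo $2$. Let $P$ be monic, squarefree and of odd degree. Its derivative is a square $Q^2$, and we call $P$ admissible if $Q$ is squarefree and non-constant. A newform $f$ with a prime $\fp\mid2$ of $K_f$ is of \emph{type $Q$} if its eigenvalues modulo $\fp$ are $0$ at the primes dividing $Q$ and $1$ at almost all others. In Section~\ref{sec:linear} we write down an $\bF_2$-linear operator $M$ on $\bF_q[x]/(Q)$ and a vector $u$. A non-degenerate sequence $S$ of auxiliary primes defines a projection $\Pi$, and $\dep(P,S)$ is the dimension of the span of the vectors $(\Pi M)^i\Pi u$.

\begin{thm}[Theorem \ref{thm:ram}]
Let $P$ be admissible and let $S=(\pi_1,\dots,\pi_n)$ be non-degenerate. If $(f,\fp)$ is of type $Q$ and $f$ has level $P\pi_1\cdots\pi_n$, then the ramification index of $\fp$ is divisible by $2^{\dep(P,S)}$.
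\end{thm}

The reason is that the Kodaira--Spencer form detects the square of the Hasse invariant, and a quantity known modulo $2$ has a square known modulo $4$. The coefficients of the Hasse invariant therefore satisfy a chain of congruences $b_i^2\equiv2b_{i+1}\pmod4$, and each link doubles the ramification.

Several tools are borrowed. Comparing the Hasse invariant with the Kodaira--Spencer map after Frobenius untwisting is an idea from \cite{KYZ,Lam1}. Its relation with logarithmic forms is familiar from indigenous bundles in odd characteristic \cite{Mo,BW}. The level raising argument is that of Ribet and Taylor \cite{Ri,Ta}. The bordered matrices of Section~\ref{sec:primes} are Rosenbrock's system matrices \cite{Ros}, and we use a form of the principle that a generic rank one perturbation removes the largest Jordan blocks \cite{HM}.

\subsection{Overview of the contents}
Section~\ref{sec:recollections} recalls the abelian variety and the crystal attached to a newform. Section~\ref{sec:linear} defines the operator $M$ and the depth.

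Sections~\ref{sec:hodge} and~\ref{sec:hasse} contain the main computation. We first identify the Hodge bundle of a form of type $Q$ modulo $\fp$, and then derive the congruences modulo $4$.

The remaining sections produce examples. Section~\ref{sec:construction} constructs forms of type $Q$, starting from one form with six punctures. Section~\ref{sec:symmetric} shows that at the resulting levels $M$ is a band matrix. In Section~\ref{sec:primes} we choose auxiliary primes that make the depth almost maximal, and Section~\ref{sec:proof} concludes.

\section{Recollections on newforms and their crystals}\label{sec:recollections}

We write $k=\bF_q$, $X=\bP^1_k$ and $F=k(x)$. A \emph{prime} of $k[x]$ is a monic irreducible polynomial. A place $v$ has residue field $k(v)$, with $q_v$ elements. Tensor products of modules are over $\bZ_2$.

\subsection{Newforms}
Let $\fn\in k[x]$ be monic and squarefree. A \emph{newform} $f$ of level $\fn$ is a cuspidal automorphic representation of $\mathrm{PGL}_2$ over $F$ that is Steinberg at $\infty$, an unramified twist of Steinberg at the primes dividing $\fn$, and unramified elsewhere. We call $\infty$ and the primes dividing $\fn$ \emph{bad}, and the other places \emph{good}. The Hecke eigenvalues $a_v$ generate a number field $K_f$. We have $a_v=\pm1$ at bad places, and $a_\infty=1$.

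By \cite{Dr,GR}, $J_0(\fn)$ has a factor $A_f$ of dimension $[K_f:\bQ]$. After an isogeny, the ring of integers of $K_f$ acts on it. At a good place, $A_f$ has good reduction and Frobenius has characteristic polynomial $T^2-a_vT+q_v$ over $K_f$. At a bad place, the reduction is purely toric and Frobenius acts on the character lattice by $a_v$. For odd $\ell$, the $\overline\bQ_\ell$-cohomology $H^1$ of $A_f$ is a sum of pairwise distinct irreducible rank 2 local systems, one for each embedding of $K_f$.

Conversely, an irreducible rank 2 local system with determinant $\overline\bQ_\ell(-1)$ and unipotent monodromy, whose restriction at $\infty$ is the parameter of the Steinberg representation, comes from a newform \cite{De,Laf}.

\begin{lemma}\label{lem:simple}
The local systems attached to $f$ remain irreducible and pairwise distinct over every finite separable extension of $F$. In particular, $A_f$ is absolutely simple.
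\end{lemma}
\begin{proof}
An irreducible subgroup of $\mathrm{GL}_2$ with a non-trivial unipotent element has $\mathrm{SL}_2$ in its Zariski closure. So the restrictions are irreducible. If two of them are isomorphic, the original local systems differ by a character. This character is everywhere unramified because the monodromy is unipotent, and then trivial because $a_\infty=1$. Hence the geometric endomorphism algebra of $A_f$ has dimension at most $[K_f:\bQ]$, and equals $K_f$.
\end{proof}

\subsection{The Dieudonn\'e crystal}
Let $\fp\mid2$ be a prime of $K_f$. Let $\fo$ be the completed ring of integers at $\fp$, with residue field $\bF$, and let $W=W(k)$. Let $\Delta$ be a finite set of places containing the bad ones. Monic lifts of its primes, together with $\infty$, define a divisor $\tilde\Delta\subset\bP^1_W$. We write $\sigma$ for the absolute Frobenius of $X$, and for its local $2$-adic lifts with $\sigma^*\tilde\Delta=2\tilde\Delta$. It always acts \emph{trivially on the coefficients} $\fo$.

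Take the logarithmic Dieudonn\'e crystal of the semistable abelian variety $A_f$ \cite[\S4]{KT}, in the contravariant normalisation. Evaluate it on $(\bP^1_W,\tilde\Delta)$ and take the $\fp$-component. This is a sheaf $\cE$ on $\bP^1_W\otimes\fo$. It is locally free, because it is so over $\bP^1_W$ and $\bP^1_W\otimes\fo$ is regular. We use the following standard properties. The last one expresses the construction of the crystal from the Raynaud uniformisation at a bad place, where the residue is the monodromy pairing.

\begin{enumerate}
\item[(E1)] $\cE$ has rank 2 and a connection $\nabla$ with logarithmic poles along $\tilde\Delta$. Its residue $\cN_v$ is zero for good $v$. Each lift $\sigma$ gives a horizontal map $\Phi\colon\sigma^*\cE\to\cE$, and these maps are related by the Taylor series of $\nabla$. Since $2^i/i!\in2\bZ_2$ for $i\ge1$, they glue modulo $2$.
\item[(E2)] For good $v$, the $[k(v):\bF_2]$-th iterate of $\Phi$ on the Dieudonn\'e module at $v$ has trace $a_v$.
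\item[(E3)] For bad $v$, the fiber along $\tilde\Delta$ is a sum $\cE^0_v\oplus\cE^1_v$ of free $W(k(v))\otimes\fo$-modules of rank one. The map $2^{-i}\Phi$ is a semilinear automorphism of $\cE_v^i$ with $[k(v):\bF_2]$-th iterate $a_v$. The residue $\cN_v$ is non-zero, kills $\cE_v^0$, maps $\cE_v^1$ into $\cE_v^0$, and satisfies $\cN_v\Phi=2\Phi\cN_v$.
\end{enumerate}

The connection on $\det\cE$ has no poles, so it is trivial and $\det\Phi$ is a constant. By (E3) at $\infty$, this constant is $2$ times a unit of $W\otimes\fo$ of norm one. By Hilbert's Theorem 90, there is a horizontal perfect alternating form on $\cE$ with $\pair{\Phi y,\Phi y'}=2\sigma\pair{y,y'}$.

For bad $v$, choose generators $e_i\in\cE_v^i$ with $\pair{e_1,e_0}=1$. Write $\Phi e_0=he_0$ and $\cN_ve_1=ce_0$. Then $\Phi e_1=2h^{-1}e_1$, and $\cN_v\Phi=2\Phi\cN_v$ becomes
\begin{equation}\label{eq:residue}
c=h^2\sigma(c),\qquad\text{where } c=\pair{e_1,\cN_ve_1}.
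\end{equation}

\subsection{The Hodge bundle and the Hasse invariant}
Let $\Lambda$ be $\bF$ or $\fo/2$, and let $\cE_\Lambda$ be the reduction of $\cE$ to $X_\Lambda=X\otimes\Lambda$. The map $\sigma$ is the relative Frobenius of $X_\Lambda$ over $\Lambda$. If $\ker\Phi\subset\sigma^*\cE_\Lambda$ is a line subbundle, it is stable under the canonical connection. By Cartier descent \cite[Theorem 5.1]{Ka70}, it is then $\sigma^*\cL_\Lambda$ for a line subbundle $\cL_\Lambda\subset\cE_\Lambda$, the \emph{Hodge bundle}.

The bundle $\cL_\bF$ always exists, because $\Phi$ has generic rank one on each component of $X_\bF$ by (E3). The bundle $\cL_{\fo/2}$ exists if $\Phi$ has no zeros on $X_\bF$, because $\Phi$ is then locally equivalent to $\diag(1,2)$. At a bad place, the fiber of $\cL_\Lambda$ is the reduction of $\cE^1_v$.

On $\cE_\Lambda/\cL_\Lambda=\cL_\Lambda^{-1}$, the map $\Phi$ induces the \emph{Hasse invariant} $\Ha\colon\sigma^*\cL_\Lambda^{-1}\to\cL_\Lambda^{-1}$. For a local generator $e$ of $\cL_\Lambda$ with dual $e^*$, we write $\Ha(\sigma^*e^*)=h_ee^*$. Taking traces in (E2) and (E3), we find at every place
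\begin{equation}\label{eq:norm}
a_v=\Nm_{k(v)\otimes\Lambda/\Lambda}\bigl(h_e(v)\bigr)\quad\text{in }\Lambda.
\end{equation}

\begin{lemma}\label{lem:untwist}
After replacing $\cE$ by a subsheaf with the same properties, $\cL_\bF$ is not stable under $\nabla$.
\end{lemma}
\begin{proof}
Suppose it is stable, and let $\cE'\subset\cE$ be its preimage. This is a vector bundle stable under $\nabla$, and $\Phi(\sigma^*\cE')\subset\fp\cE\subset\cE'$. It satisfies (E1)--(E3), and its fiber at $\infty$ is $\fp\cE^0_\infty\oplus\cE^1_\infty$. Passing to $\cE'$ thus divides the non-zero matrix entry of $\cN_\infty$ by a uniformizer. This can happen only finitely often.
\end{proof}

From now on $\cE$ is chosen as in this lemma.

\section{Admissible levels and the depth}\label{sec:linear}

\subsection{The operators $J$ and $M$}
A monic squarefree $P\in k[x]$ of degree $2d+1\ge3$ can be written as $P=R^2+xQ^2$, with $Q$ monic of degree $d$ and $\deg R\le d$. Then $P'=Q^2$. We call $P$ \emph{admissible} if $Q$ is squarefree, and we assume this from now on. Let $D$ be the divisor formed by the zeros of $P$ and $\infty$, and let $Z$ be the divisor of zeros of $Q$. The form
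\[
\omega=\dlog P
\]
has divisor $2Z-D$, and all its residues are $1$. The case $d=1$ is that of four punctures.

Let $V=k[x]/(Q)$, viewed as a vector space over $\bF_2$. Squaring is an automorphism of $V$, and $\pair{g,\lambda}=\Tr_{V/\bF_2}(g\lambda)$ is a perfect pairing. Let $w$ run over the roots of $Q$ in $\bar k$, and let $g_w$ be the value of $g\in V$ at $w$. We put
\[
\hat g=\sum_w\frac{g_w}{x-w}\in F,\qquad (Hg)_w=\sum_{w'\ne w}\frac{g_{w'}}{w-w'}.
\]
The functions $\hat g$ are the sections of $\cO(Z)$ that vanish at $\infty$. In the coordinate $t=x-w$ we have $\hat g=g_wt^{-1}+(Hg)_w+O(t)$. Define $\rho\in V^\times$ and $\gamma\in V$ by
\begin{equation}\label{eq:rhogamma}
R/Q=\rho_wt^{-1}+\gamma_w+w^{1/2}+O(t).
\end{equation}
Then $P/P'=\rho_w^2t^{-2}+\gamma_w^2+O(t)$ and $\omega=(\rho_w^{-2}t^2+O(t^4))\,dt$.

\begin{defin}
We define $u=(\rho\gamma)^{1/2}\in V$, and $\bF_2$-linear endomorphisms of $V$ by
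\begin{align*}
J\lambda&=\rho\lambda^{1/2}+\rho\gamma\lambda+\rho H(\rho\lambda)+\rho^2\lambda^2,\\
Mg&=g+J(\rho^{-1}g^{1/2})=\rho^{1/2}g^{1/4}+\gamma g^{1/2}+\rho H(g^{1/2}).
\end{align*}
\end{defin}

We write $C$ for the Cartier operator and $P^{[2]}$ for the second divided derivative.

\begin{lemma}\label{lem:J}
\begin{enumerate}
\item For $\lambda\in V$, there is a unique $\nu_\lambda\in H^0(X,\Omega(D))$ with residue $0$ at $\infty$ and $\nu_\lambda=(\lambda_w+\lambda_w^2t+O(t^2))\,dt$ at each $w$. It satisfies $C\nu_\lambda+\nu_\lambda=\widehat{J\lambda}\,\omega$.
\item The form $\pair{J\lambda,\lambda'}$ is symmetric, and $\pair{J\lambda,\lambda}=\pair{u,\lambda}$.
\item The element $\lambda_0=(P^{[2]}/P)^{1/2}\in V$ satisfies $J\lambda_0=u$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Uniqueness holds because $\omega$ spans $H^0(\Omega(D-2Z))$. Put $a=\rho\lambda^{1/2}$ and $b=\rho\lambda$. Then $\nu_\lambda=(\hat a^2+\widehat{b^2})\,\omega$ has the required expansions, and $C(\hat a^2\omega)=\hat a\omega$. Let $G=\sum_w b_ww^{1/2}/(x-w)$. We have
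\[
\widehat{b^2}=G^2+x\hat b^2=(G+\hat bR/Q)^2+P\,(\hat b/Q)^2 .
\]
Since $C(P\omega)=C(dP)=0$, this gives $C(\widehat{b^2}\omega)=(G+\hat bR/Q)\,\omega$. The function $G+\hat bR/Q$ vanishes at $\infty$, and by \eqref{eq:rhogamma} its polar part at $w$ is $a_w^2t^{-2}+(\gamma b+\rho Hb)_wt^{-1}$. Therefore $(C\nu_\lambda+\nu_\lambda)/\omega$ is the function attached to $a+\gamma b+\rho Hb+b^2=J\lambda$.

(2) The trace is invariant under squaring. So the first and last terms of $J$ contribute $\Tr(\rho^2(\lambda\lambda'^2+\lambda^2\lambda'))$, which is alternating. The form $\pair{Hg,g'}$ is also alternating. The remaining term $\Tr(\rho\gamma\lambda\lambda')$ is symmetric, with diagonal $\pair{u,\lambda}$.

(3) Put $\alpha=H(1)$ and $b=\rho\lambda_0$. We have $Q=Q'(w)\,t\,(1+\alpha_wt+\cdots)$. Multiplying the expansion of $P/P'$ by $Q^2$ gives $P=Q'^2\rho^2$ and $P^{[2]}=Q'^2(\gamma+\rho\alpha)^2$ in $V$. On the other hand, $P^{[2]}=R'^2+xQ'^2$. Hence
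\[
b=\gamma+\rho\alpha=R'/Q'+x^{1/2}.
\]
The function attached to $R'/Q'$ is $R'/Q$. Since $R''=0$, its constant terms give $H(R'/Q')=\alpha R'/Q'$. Directly from the definition, $H(x^{1/2})=\alpha x^{1/2}+\alpha^{1/2}$. So $Hb=\alpha b+\alpha^{1/2}$, and
\[
J\lambda_0=(\rho b)^{1/2}+(\gamma+\rho\alpha+b)\,b+\rho\alpha^{1/2}=(\rho\gamma)^{1/2}.\qedhere
\]
\end{proof}

\subsection{Auxiliary primes}
For a prime $\pi\nmid Q$, put $\lambda_\pi=\pi'/\pi\in V$. Writing $\pi'/\pi$ as a sum over the roots of $\pi$, we find
\begin{equation}\label{eq:dlog}
\dlog\pi=(\lambda_{\pi,w}+\lambda_{\pi,w}^2t+O(t^2))\,dt,\qquad
\Tr_{k(\pi)/\bF_2}\hat g(\pi)=\pair{g,\lambda_\pi}.
\end{equation}
If $\pi\mid P$, then $\nu_{\lambda_\pi}=\dlog\pi+(\deg\pi)\,\omega$ is fixed by $C$. Therefore
\begin{equation}\label{eq:kernel}
J\lambda_\pi=0\qquad\text{for }\pi\mid P.
\end{equation}

\begin{defin}
Let $S=(\pi_1,\dots,\pi_n)$, with $n\ge0$, be a sequence of primes not dividing $PQ$, and put $\lambda_i=\lambda_{\pi_i}$. We call $S$ \emph{non-degenerate} if the matrix
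\[
B=\bigl(\pair{J\lambda_j,\lambda_i}\bigr)_{1\le i,j\le n}
\]
is invertible. The $\pi_i$ are then distinct, and the $J\lambda_j$ form a basis of a complement to $V_S=\{\lambda_1,\dots,\lambda_n\}^\perp$. Let $\Pi\colon V\to V_S$ be the resulting projection. We define
\[
\dep(P,S)=\dim_{\bF_2}\operatorname{span}\{(\Pi M)^i\,\Pi u: i\ge0\}.
\]
\end{defin}

\section{Identifying the Hodge bundle with $\cO(Z)$}\label{sec:hodge}

In this section we show that the eigenvalues modulo $\fp$ determine the Hodge bundle and the Kodaira--Spencer form.

\begin{defin}
A pair $(f,\fp)$ is of \emph{type $Q$} if $a_v\equiv0\pmod\fp$ for all $v\mid Q$, and $a_v\equiv1\pmod\fp$ for all but finitely many $v$.
\end{defin}

Let $\pi_1,\dots,\pi_n$ be primes not dividing $PQ$. We take $\Delta=D+\pi_1+\dots+\pi_n$.

\begin{prop}\label{prop:hodge}
Suppose the $J\lambda_i$ are linearly independent. Let $(f,\fp)$ be of type $Q$, with level dividing $P\pi_1\cdots\pi_n$.
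\begin{enumerate}
\item The bundle $\cL_\bF$ has a section $e$ with divisor $Z$ such that $h_e=1$ and $\pair{e,\nabla e}\in\bF^\times\omega$.
\item The bundle $\cL_{\fo/2}$ exists.
\item The level is divisible by $P$, and $a_v\equiv1\pmod\fp$ for every $v\nmid Q$.
\end{enumerate}
\end{prop}
\begin{proof}
Let $U\subset X$ be the open set where $a_v\not\equiv0$. By \eqref{eq:norm}, $\Ha$ is invertible over $U$. Its fixed sections form a rank one \'etale local system of $\bF$-vector spaces \cite[\S4.1]{Ka73}, on which geometric Frobenius at $v$ acts by $a_v$. By Chebotarev's theorem this local system is trivial. So $\cL_\bF$ has a generator $e$ over $U$ with $h_e=1$.

Let $\mu(y)$ be the order of $e$ at a closed point $y\in X_\bF$. Then
\begin{equation}\label{eq:order}
\operatorname{ord}_y\Ha=2\mu(\sigma y)-\mu(y)\ge0 .
\end{equation}
The points above a place $v$ form one cycle under $\sigma$, say of length $l$. Going around it gives $\mu(y)\ge2^{-l}\mu(y)$, strictly if $\Ha$ vanishes at a point above $v$. Hence $e$ is a regular section and vanishes along $Z$.

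Consequently $\eta=\pair{e,\nabla e}$ is a section of $\Omega(\Delta-2\operatorname{div}e)\subset\Omega(\Delta-2Z)$. It is non-zero by Lemma~\ref{lem:untwist}. Its residues are zero at good places, and are fixed by $\sigma$ at bad places by \eqref{eq:residue}. So $\eta=\sum_{\pi}c_\pi\dlog\pi$ with $c_\pi\in\bF$, where $\pi$ runs over the primes in $\Delta$.

Since $\eta$ vanishes on $Z$, we have $\sum c_\pi\lambda_\pi=0$ in $V\otimes\bF$. Applying $J$ and using \eqref{eq:kernel} gives $c_{\pi_i}=0$ for all $i$. Thus $\eta$ is a section of $\Omega(D-2Z)$ with residues in $\bF$, so $\eta\in\bF^\times\omega$. The divisor of $\omega$ as a section of $\Omega(\Delta)$ is $2Z+\sum\pi_i$, so $\operatorname{div}e=Z$. This proves (1).

By \eqref{eq:order}, $\Ha$ has simple zeros along $Z$ and no others. The connection is regular along $Z$, so a zero of the horizontal map $\Phi$ there would have order at least $2$. Hence $\Phi$ has no zeros, which proves (2). Finally, (3) follows from the non-zero residues of $\eta$ along $D$ and from \eqref{eq:norm}.
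\end{proof}

\section{Determining the Hasse invariant modulo 2}\label{sec:hasse}

This section proves the following theorem.

\begin{thm}\label{thm:ram}
Let $P$ be admissible and let $S=(\pi_1,\dots,\pi_n)$ be non-degenerate. If $(f,\fp)$ is of type $Q$ and $f$ has level $P\pi_1\cdots\pi_n$, then the ramification index of $\fp$ is divisible by $2^{\dep(P,S)}$.
\end{thm}

We keep these hypotheses throughout the section. The maps $\sigma$, $C$, $J$, $M$, $\Pi$, $g\mapsto\hat g$ and $\lambda\mapsto\nu_\lambda$ are $\bF_2$-linear, and we extend them linearly to coefficients in quotients of $\fo/2$.

Since $H^1(X,\cO)=0$, the section of Proposition~\ref{prop:hodge} lifts to a trivialising section $e$ of $\cL_{\fo/2}(-Z)$. The function $h=h_e$ is $1$ modulo $\fp$. It has at most simple poles along $Z$, because $h_{e/Q}=Qh$. By \eqref{eq:norm}, $h(\infty)$ has norm $a_\infty=1$. By Hilbert's Theorem 90 we can therefore multiply $e$ by a unit of $k\otimes\fo/2$, whose reduction lies in $\bF^\times$, to get $h(\infty)=1$. Then
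\[
h=1+\hat b,\qquad b\in V\otimes(\fp/2\fo).
\]

\subsection{The Kodaira--Spencer form modulo 4}
Let $\tilde Q\in W[x]$ be a monic lift of $Q$. At a root $\tilde w\in W(\bar k)$ of $\tilde Q$, we use the coordinate $t=x-\tilde w$.

\begin{lemma}\label{lem:eta}
There is a form $\eta\in H^0(\bP^1_W,\Omega(\tilde\Delta))\otimes\fo/4$ lifting $\pair{e,\nabla e}$ such that
\begin{enumerate}
\item $\Res_v\eta=h(v)^2\,\sigma(\Res_v\eta)$ for all $v\in\Delta$; and
\item at each $\tilde w$, the coefficient of $t\,dt$ in $\eta$ is zero.
\end{enumerate}
Here $h(v)^2$ is well defined modulo $4$.
\end{lemma}
\begin{proof}
Let $\tilde e$ be a local lift of $e$ to $\cE/4$. Replacing it by $\tilde e+2y$ changes $\pair{\tilde e,\nabla\tilde e}$ by $2\,d\pair{e,y}$. For lifts on an open cover, the functions $\pair{e,y}$ form a \v Cech cocycle of $\cO_X\otimes\fo/2$, and this is a coboundary. So there is a global form $\eta$ that locally differs from each $\pair{\tilde e,\nabla\tilde e}$ by a form $2\,dg$, with $g$ regular.

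At $v\in\Delta$, choose $\tilde e$ with value in $\cE^1_v/4$. Then (1) is \eqref{eq:residue}. Near $Z$, choose $\tilde e$ divisible by $\tilde Q$. Then $\pair{\tilde e,\nabla\tilde e}$ is divisible by $\tilde Q^2$, and the coefficient of $t\,dt$ in $2\,dg$ is divisible by $4$. This gives (2).
\end{proof}

Let $\tilde P$ be the monic lift of $P$ determined by $\tilde\Delta$, and put $\tilde\omega=\dlog\tilde P$. By (1), $\Res_\infty\eta$ lies in $\fo/4$, and it is a unit. We multiply $\eta$ by a unit of $\fo/4$ so that $\Res_\infty\eta=\Res_\infty\tilde\omega$. Properties (1) and (2) are preserved, and now $\eta\equiv\omega\pmod\fp$. Since $\tilde P'(\tilde w)$ is even, the coefficient of $t\,dt$ in $\tilde\omega$ is
\begin{equation}\label{eq:omega1}
\bigl(2\tilde P^{[2]}/\tilde P-(\tilde P'/\tilde P)^2\bigr)(\tilde w)\equiv2\lambda_{0,w}^2\pmod4 .
\end{equation}

\subsection{Formula for the Hasse invariant}

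\begin{prop}\label{prop:formula}
For every linear form $\phi\colon V\to\bF_2$, the element $\phi(b)\in\fo/2$ satisfies
\[
\phi(b)^2\equiv2\bigl(\phi(\Pi u)+\phi(\Pi Mb)\bigr)\pmod4 .
\]
\end{prop}
\begin{proof}
Choose a basis $g_\alpha$ of $V$ and write $b=\sum g_\alpha\otimes b_\alpha$ with $b_\alpha\in\fp$. Lift $\eta-\tilde\omega$ to a form with coefficients in $\fo$ and residue $0$ at $\infty$. Let $\iota\in\fp$ be a greatest common divisor of $2$, the $b_\alpha^2$ and this form. We put
\[
s=2/\iota,\qquad \nu=(\eta-\tilde\omega)/\iota,\qquad \kappa=\sum_\alpha g_\alpha\otimes b_\alpha^2/\iota .
\]
These are not all zero modulo $\fp$. We regard them, and $b$, as having coefficients in the $\bF_2$-algebra $\Lambda=\fo/\iota$.

Note that $\iota^2$ divides $4$, and $\iota$ divides every $b_\alpha b_\beta$. Therefore
\begin{equation}\label{eq:squares}
\phi(b)^2\equiv\iota\,\phi(\kappa),\qquad
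h(v)^2\equiv1+\iota\bigl(s\hat b(v)+\sigma\hat\kappa(v)\bigr)\pmod{\iota^2}.
\end{equation}

\emph{Step 1: the residues.} The residues of $\tilde\omega$ are odd integers along $D$ and zero elsewhere. So Lemma~\ref{lem:eta}(1) and \eqref{eq:squares} show that $c_i=\Res_{\pi_i}\nu$ lies in $\Lambda$, and that
\[
(1+\sigma)\Res_v\nu=s\hat b(v)+\sigma\hat\kappa(v)\qquad\text{for }v\in D.
\]
The form
\[
\nu'=\nu+s\hat b\,\omega+\sum_ic_i\dlog\pi_i
\]
lies in $H^0(\Omega(D))\otimes\Lambda$ and satisfies $(1+\sigma)\Res_v\nu'=\sigma(\hat\kappa+s\hat b)(v)$. The operator $C$ acts on residues by $\sigma^{-1}$, and a section of $\Omega(D)$ is determined by its residues. Hence
\begin{equation}\label{eq:cartier}
C\nu'+\nu'=(\hat\kappa+s\hat b)\,\omega .
\end{equation}

\emph{Step 2: the expansion along $Z$.} By Lemma~\ref{lem:eta}(2) and \eqref{eq:omega1}, the coefficient of $t\,dt$ in $\nu$ is $s\lambda_0^2$. By \eqref{eq:dlog} and the expansion of $\omega$, the coefficient of $t\,dt$ in $\nu'$ is then $\sigma\xi$, where
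\[
\xi=s\lambda_0+s\rho^{-1}\sigma^{-1}(b)+\sum_ic_i\lambda_i\in V\otimes\Lambda .
\]
So the coefficient of $dt$ in $C\nu'$ is $\xi$. The right side of \eqref{eq:cartier} vanishes along $Z$, so the coefficient of $dt$ in $\nu'$ is $\xi$ as well. Comparing residues at $\infty$, we get
\begin{equation}\label{eq:nu}
\nu'=\nu_\xi+\Bigl(\sum_ic_i\deg\pi_i\Bigr)\omega .
\end{equation}
Now \eqref{eq:cartier} and Lemma~\ref{lem:J}(1) give $\kappa+sb=J\xi$. By Lemma~\ref{lem:J}(3) and the definition of $M$, this reads
\begin{equation}\label{eq:kappa}
\kappa=s(u+Mb)+\sum_ic_iJ\lambda_i .
\end{equation}

\emph{Step 3: the auxiliary primes.} Since $\pi_i$ is bad, $a_{\pi_i}=\pm1$ equals $1$ in $\Lambda$. By \eqref{eq:norm} and \eqref{eq:dlog} it also equals $1+\pair{b,\lambda_i}$, because the products $b_\alpha b_\beta$ vanish in $\Lambda$. So $\pair{b,\lambda_i}=0$ in $\Lambda$, and \eqref{eq:squares} gives $\pair{\kappa,\lambda_i}=0$. In other words, $\Pi\kappa=\kappa$.

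Pairing \eqref{eq:kappa} with the $\lambda_j$ and inverting $B$, we see that each $c_i$ is a multiple of $s$. So are $\kappa$ and $\xi$, and by \eqref{eq:nu} so is $\nu$. By the choice of $\iota$, it follows that $s$ is a unit. We may therefore take $\iota=2$. Applying $\Pi$ to \eqref{eq:kappa} gives $\kappa=\Pi u+\Pi Mb$ modulo $2$, and \eqref{eq:squares} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ram}]
Put $l=\dep(P,S)$ and assume $l\ge1$. The vectors $(\Pi M)^i\Pi u$ with $0\le i<l$ are linearly independent. Choose $\phi$ that is $1$ on the last of them and $0$ on the others. Let $b_i\in\fp$ lift $\phi((\Pi M)^ib)$. Proposition~\ref{prop:formula}, applied to $\phi\circ(\Pi M)^i$, gives
\[
b_i^2\equiv2b_{i+1}\quad(i<l-1),\qquad b_{l-1}^2\equiv2(1+b_l)\pmod4 .
\]
Normalise the valuation so that $2$ has valuation $1$. Then $b_{l-1}$ has valuation $\frac12$. By descending induction, $b_i$ has valuation $1-2^{i-l}$; the error terms play no role because these numbers are less than $1$. Thus $b_0\in\fo$ has valuation $1-2^{-l}$.
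\end{proof}

\section{Construction of newforms of type $Q$}\label{sec:construction}

For odd $m\ge1$, put
\[
P_m=x\,(x^{4m}+x^{3m}+x^{2m}+x^m+1),\qquad Q_m=x^{2m}+x^m+1 .
\]
Both are squarefree and $P_m'=Q_m^2$, so $P_m$ is admissible. The result of this section is the following.

\begin{prop}\label{prop:existence}
Let $S=(\pi_1,\dots,\pi_n)$ be non-degenerate for $P_m$. Then there is a pair $(f,\fp)$ of type $Q_m$ with level $P_m\pi_1\cdots\pi_n$.
\end{prop}

\subsection{A newform with six punctures}

\begin{lemma}\label{lem:sqrt3}
For $q=2$, there is a newform $f_1$ with $a_{x+1}=\sqrt3$ whose level divides $P_1$ and is divisible by $x$.
\end{lemma}
\begin{proof}
Consider the twisted polynomial ring $\bF_4\{\tau\}$, with $\tau c=c^2\tau$ and $x=\tau^2$. It is a maximal order in the quaternion algebra ramified at $x$ and $\infty$; this algebra also underlies the graphs of \cite{Mor}. The order is Euclidean, with unit group $\bF_4^\times$.

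Let $z\in\bF_{16}$ have order $5$, so that $\zeta=z+z^{-1}$ has order $3$. We split the order modulo the prime $P_1/x$ by $c\mapsto\diag(c,c^2)$ and $\tau\mapsto\left(\begin{smallmatrix}0&z\\z&0\end{smallmatrix}\right)$. The quaternionic forms of Eichler level $P_1/x$ are then the $\bF_4^\times$-invariant functions on $\bP^1(\bF_{16})$. The elements of reduced norm $x+1$ are the nine products $c'(\tau+1)c$ with $c,c'\in\bF_4^\times$. So
\[
(T_{x+1}\varphi)(y)=\sum_{c\in\bF_4^\times}\varphi(g(cy)),\qquad g(y)=\frac{y+z}{zy+1}.
\]
The map $g$ commutes with $y\mapsto1/y$. It sends $0$ to $z$, and
\[
(z,\ z\zeta,\ z\zeta^2)\mapsto(0,\ z^{-2}\zeta,\ z^2\zeta),\qquad
(z^2,\ z^2\zeta,\ z^2\zeta^2)\mapsto(\zeta,\ z\zeta^2,\ z^{-1}\zeta^2).
\]
Let $\varphi$ be the invariant function with $\varphi(1/y)=-\varphi(y)$ that takes the values $\sqrt3,1,0$ at $0,z,z^2$. Then $T_{x+1}\varphi$ takes the values $3,\sqrt3,0$ there, so $T_{x+1}\varphi=\sqrt3\,\varphi$. This eigenspace contains a non-constant Hecke eigenform, and the Jacquet--Langlands correspondence \cite{JL} gives $f_1$.
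\end{proof}

\begin{lemma}\label{lem:seed}
For every $\fp\mid2$, the pair $(f_1,\fp)$ is of type $Q_1$.
\end{lemma}
\begin{proof}
Here $X_\bF=\bP^1_\bF$ and $\deg D=6$. By Lemma~\ref{lem:untwist}, the Kodaira--Spencer map $\cL_\bF^{2}\to\Omega(D)$ is non-zero, so $\deg\cL_\bF\le2$. The Hasse invariant is a binary form of degree $\deg\cL_\bF$. By \eqref{eq:norm}, its values at $(0,1)$, $(1,1)$ and $(1,0)$ are the reductions of $\pm1$, $\sqrt3$ and $1$. All three equal $1$.

No linear form has these values. If the degree were $0$, then $\Phi$ would have no zeros, so $\cL_{\fo/2}$ would exist and be trivial. Its Hasse invariant would be constant, and \eqref{eq:norm} would give $\sqrt3\equiv1\pmod2$, which is false. So the degree is $2$, and the three values force the form to be the homogenisation of $x^2+x+1$. The lemma follows from \eqref{eq:norm}.
\end{proof}

\subsection{Pullback and level raising}

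\begin{proof}[Proof of Proposition~\ref{prop:existence}]
We construct a pair of type $Q_m$ and level $P_m\pi_1\cdots\pi_i$ by induction on $i$.

For $i=0$, pull back a local system of $f_1$ along $\bP^1_k\to\bP^1_{\bF_2}$, $x\mapsto x^m$. By Lemma~\ref{lem:simple} the result is irreducible, so it comes from a newform of level dividing $P_m$. If $v$ lies over a good place $v_1$, its eigenvalue is congruent to $a_{v_1}^{[k(v):k(v_1)]}$ modulo $2$. So we get a pair of type $Q_m$. By Proposition~\ref{prop:hodge}(3), its level is $P_m$.

Suppose we have a pair of level $\fn=P_m\pi_1\cdots\pi_{i-1}$, and put $\pi=\pi_i$. Take the quaternion algebra ramified at $\infty,\pi_1,\dots,\pi_{i-1}$, and also at $x$ if $i$ is odd. Let $\cM$ and $\cM'$ be the modules of $\bZ_2$-valued functions on the ideal classes of Eichler $k[x]$-orders of reduced discriminants $\fn$ and $\fn\pi$. The unit groups of such orders are finite. They have odd order, since a division algebra of characteristic $2$ has no element of order $2$. So the usual weighted pairings on $\cM$ and $\cM'$ are perfect.

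The Hecke operators $T_v$ with $v\nmid\fn\pi\infty$ are self-adjoint. We localise at the maximal ideal
\[
\fm=\bigl(2,\ \ T_v\text{ for }v\mid Q_m,\ \ T_v-1\text{ for }v\nmid Q_m\bigr).
\]
This removes the constant functions, on which $T_v$ acts by the odd number $1+q_v$. These are the only functions that factor through the reduced norm, because $k[x]$ is a principal ideal domain. By \cite{JL}, the eigenforms in $\cM'_\fm\otimes\overline\bQ_2$ therefore give pairs of type $Q_m$, with level dividing $\fn\pi$ and divisible by $\pi_1\cdots\pi_{i-1}$. By Proposition~\ref{prop:hodge}(3), their levels are divisible by $P_m$. It remains to find one whose level is divisible by $\pi$.

The degeneracy map $j\colon\cM_\fm^{\oplus2}\to\cM'_\fm$ is injective modulo $2$. Indeed, the components of an element of the kernel are invariant under two adjacent maximal compact subgroups at $\pi$, hence under $\mathrm{SL}_2(F_\pi)$. By strong approximation they factor through the reduced norm.

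If no eigenform were new at $\pi$, then $j$ would be rationally surjective, hence an isomorphism. Since the pairings are perfect,
\[
j^*j=\begin{pmatrix}1+q_\pi&T_\pi\\T_\pi&1+q_\pi\end{pmatrix}
\]
would be invertible on $\cM_\fm^{\oplus2}$. But by Proposition~\ref{prop:hodge}(3), the given form of level $\fn$ occurs in $\cM_\fm$ and has $a_\pi\equiv1$. So $(1+q_\pi)^2-a_\pi^2$ is not a unit, a contradiction.
\end{proof}

\section{Properties of the operators at level $P_m$}\label{sec:symmetric}

From now on $P=P_m$, where $m$ has no prime factors other than $3$ and $5$. We put
\[
N=\dim_{\bF_2}V=2m\,[k:\bF_2].
\]
For an endomorphism $L$ of $V$, we write $L^t$ for its transpose with respect to the trace pairing.

\begin{lemma}\label{lem:u}
We have $\rho^2=x^3$, $\gamma^2=x$ and $u=x$.
\end{lemma}
\begin{proof}
Put $y=x^m$, so that $R=x^{(m+1)/2}(1+y)$. In $V$ we have $y^2+y+1=0$ and $xQ'=y$. Hence $\rho^2=R^2/Q'^2=x^3$. The constant term in \eqref{eq:rhogamma} is $\rho\,(R'/R+Q^{[2]}/Q')$. It vanishes, because $xR'/R=\frac{m+1}2+y^2$ and $xQ^{[2]}/Q'=\frac{m-1}2+y$. So $\gamma=x^{1/2}$.
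\end{proof}

\begin{remark}
For $q=2$ and $m=1$, one finds $Mu=u$, so $\dep(P_1,\emptyset)=1$. Since $\hat u=x/Q_1$ has value $1$ at $x=1$, Proposition~\ref{prop:formula} says that $a_{x+1}-1$ has valuation $\frac12$. This agrees with Lemma~\ref{lem:sqrt3}.
\end{remark}

\begin{prop}\label{prop:band}
\begin{enumerate}
\item The vector $u\ne0$ lies in an $M$-stable subspace $V_0$ of dimension $2[k:\bF_2]$.
\item For each $\epsilon>0$ there is an $n_0$, independent of $m$, such that $V$ has an $\bF_2[M]$-submodule of codimension at most $\epsilon N$ with $n_0$ generators.
\item Each non-trivial $\bF_2$-linear combination of $J$, $MJ$ and $(MJ)^t$ has a kernel of dimension $o(N)$ as $m\to\infty$.
\end{enumerate}
\end{prop}
\begin{proof}
The ring $V$ is graded by $\bZ/m$, with $x$ of degree $1$. Each graded piece has dimension $2[k:\bF_2]$. Squaring doubles degrees, $H$ lowers them by $1$, and $\rho$ and $\gamma$ have degrees $3/2$ and $1/2$. Let $V_j$ and $V'_j$ be the pieces of degrees $j+1$ and $j-1$, so that $V_j$ is dual to $V'_{-j}$. The terms in the definitions of $J$ and $M$ give maps
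\[
J\colon V'_j\to V_{j/2},\ V_j,\ V_{2j},\qquad\qquad M\colon V_j\to V_{j/4},\ V_{j/2}.
\]
The terms $V_j'\to V_{j/2}$, $V'_j\to V_{2j}$ and $V_j\to V_{j/4}$ are bijective. Since $u=x\in V_0$, we get (1).

Consider the orbits of multiplication by $2$ on $\bZ/m$. The number $2$ is a primitive root modulo all powers of $3$ and of $5$, and the two orders have greatest common divisor at most $2$. So for each divisor $g$ of $m$, the $j$ with $\gcd(j,m)=g$ form at most two orbits. In particular there are $O(\log^2m)$ orbits.

The sum of the $V_j$ over an orbit is generated under $M$ by two consecutive pieces $V_j$ and $V_{j/2}$. Choose $G$ such that $\sum1/g<\epsilon$, where $g$ runs over the integers $3^a5^b>G$. The $j$ with $\gcd(j,m)\le G$ form at most $2G$ orbits, and at most $\epsilon m$ residues remain. This proves (2).

A combination as in (3) is a sum of maps $L_i\colon V'_j\to V_{2^ij}$ with $-3\le i\le3$. If it involves $MJ$, then $L_{-3}$ is bijective. If it involves $(MJ)^t$, then $L_3$ is bijective. Otherwise it is $J$, whose extreme terms are bijective. In each case, the components of a vector in the kernel satisfy a recurrence that determines them along an orbit from six consecutive ones. So the kernel has dimension $O(\log^2m)$.
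\end{proof}

\section{Choice of the auxiliary primes}\label{sec:primes}

Without auxiliary primes the depth is bounded, because $u\in V_0$. We now show that a bounded number of them makes it almost $N$.

\begin{thm}\label{thm:primes}
For every $\epsilon>0$ there are $n\ge1$ and $c>0$ with the following property. Fix $\beta>0$, let $m$ be large, and let $r_1,\dots,r_n\ge\beta m$ be integers. Then a proportion at least $c$ of the sequences $S$ of primes of degrees $r_1,\dots,r_n$ is non-degenerate and satisfies
\[
\dep(P_m,S)\ge(1-2\epsilon)N .
\]
\end{thm}

The first $n-1$ primes will make the operator almost cyclic, and the last will move $u$ to an almost cyclic vector. We take $n$ even with $n\ge n_0+4$, where $n_0$ is as in Proposition~\ref{prop:band}. We choose the $\pi_i$ independently and uniformly among the primes of degree $r_i$ not dividing $PQ$. All limits are for $m\to\infty$.

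\subsection{Equidistribution}
Let $0\ne g\in V$. By \eqref{eq:dlog}, $\pi\mapsto(-1)^{\pair{g,\lambda_\pi}}$ is the character of the cover $y^2+y=\hat g$. This cover is ramified, with conductor at most $2Z$. By Weil's theorem, the mean of the character is $O(mq^{-r_i/2})$. Hence, for large $m$,
\begin{equation}\label{eq:bias}
\bigl|\bE(-1)^{\pair{g,\lambda_i}}\bigr|\le2^{-\beta N/5},\qquad
\bigl|\Pr(\lambda_i\in U)-2^{-\operatorname{codim}U}\bigr|\le2^{-\beta N/5}
\end{equation}
for every affine subspace $U\subset V$. The second bound follows from the first by Fourier inversion.

\begin{lemma}\label{lem:event}
For large $m$, the following hold together with probability bounded below in terms of $q$ and $n$.
\begin{enumerate}
\item[(a)] $\pair{V_0,\lambda_i}=0$ for $i<n$, and $\pair{u,\lambda_n}=1$.
\item[(b)] For $i<j$, we have $B_{ij}=1$ if and only if $j=i+1$.
\item[(c)] For odd $i\ge3$, the sum $\xi_i=\lambda_1+\lambda_3+\dots+\lambda_i$ satisfies $\pair{MJ\xi_i,\xi_i}=1$.
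\end{enumerate}
\end{lemma}
\begin{proof}
Let $\mathbf t$ record, for each $i$, the linear form $\pair{\cdot,\lambda_i}$ on $V_0$ and the value $\pair{MJ\lambda_i,\lambda_i}$. Let $\mathbf y$ record the $3\binom n2$ values $\pair{L\lambda_j,\lambda_i}$, for $i<j$ and $L\in\{J,MJ,(MJ)^t\}$. Condition (a) depends only on $\mathbf t$, and its probability is bounded below by \eqref{eq:bias}. For each value of $\mathbf t$, some value of $\mathbf y$ implies (b) and (c). So it suffices to show that
\[
\Pr(\mathbf t=t,\ \mathbf y=y)=2^{-3\binom n2}\Pr(\mathbf t=t)+o(1).
\]

By Fourier inversion, we must show that the mean of $1_{\mathbf t=t}$ times a non-trivial character of $\mathbf y$ tends to zero. For some $i<j$, the character involves a non-trivial combination $L$ of the three operators. After fixing the other primes, the mean becomes
\[
\bE\bigl[\alpha(\pi_i)\,\alpha'(\pi_j)\,(-1)^{\pair{L\lambda_j,\lambda_i}}\bigr],\qquad|\alpha|,|\alpha'|\le1 .
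\]
Let $\lambda'_j$ be an independent copy of $\lambda_j$. By the Cauchy--Schwarz inequality and \eqref{eq:bias}, the square of this mean is at most
\[
\bE_{\lambda_j,\lambda_j'}\bigl|\bE_{\lambda_i}(-1)^{\pair{L(\lambda_j+\lambda'_j),\lambda_i}}\bigr|\le2^{-\operatorname{rank}L}+2\cdot2^{-\beta N/5}.
\]
This tends to zero by Proposition~\ref{prop:band}(3).
\end{proof}

\subsection{Bordered matrices}
For $0\le i\le n$, consider the square matrix of size $N+i$ over $\bF_2[\theta]$ given by
\[
\cP_i=\begin{pmatrix}\theta-M&J\lambda_1\ \cdots\ J\lambda_i\\[2pt]
\bigl(\pair{\cdot,\lambda_a}\bigr)_{a\le i}&0\end{pmatrix},
\]
and let $\cC_i$ be its cokernel. The degree of $\det\cP_i$ is at most $N$.

\begin{lemma}\label{lem:regular}
Assume conditions (a)--(c) of Lemma~\ref{lem:event}. Then $S$ is non-degenerate, $\det\cP_i\ne0$ for $2\le i\le n$, and
\[
\dep(P_m,S)\ge N-n-\dim V_0-\dim\cC_{n-1}/(J\lambda_n).
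\]
Here $(g)$ denotes the submodule generated by the image of $g\in V$.
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:J}(2) and (a), the matrix $B$ is symmetric and $B_{ii}=0$ for $i<n$. By (b), its leading block $B_i$ of size $i<n$ is the adjacency matrix of a path. This block is invertible for even $i$. For odd $i$, its kernel is spanned by $z=(1,0,1,\dots,0,1)^t$, and its adjugate is $zz^t$. Expanding along the last row gives $\det B=B_{nn}\det B_{n-1}+\det B_{n-2}=1$.

As a series in $\theta^{-1}$, we have
\[
\det\cP_i=\theta^{-i}\det(\theta-M)\,\det\bigl(B_i+\theta^{-1}\bigl(\pair{MJ\lambda_b,\lambda_a}\bigr)_{a,b\le i}+\cdots\bigr).
\]
The last factor has constant term $1$ for even $i$. For odd $i\ge3$, its coefficient of $\theta^{-1}$ is $1$ by (c). So $\det\cP_i\neq0$.

The module $\cC_n$ is generated by $V$ and further elements $\delta_1,\dots,\delta_n$, with relations
\[
J\lambda_j=0,\qquad(\theta-M)g=\sum_i\pair{g,\lambda_i}\,\delta_i\quad\text{for }g\in V[\theta].
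\]
The relations for $g=J\lambda_j$ eliminate the $\delta_i$. Those for $g\in V_S$ then identify $\cC_n$ with $V_S$, with $\theta$ acting as $\Pi M$ and $u$ mapping to $\Pi u$. Hence $\dim\cC_n/(u)=N-n-\dep(P_m,S)$.

Let $\mu(\theta)$ be the minimal polynomial of $u$ under $M$, and take $g=\mu(\theta)(\theta-M)^{-1}u\in V_0[\theta]$. Its leading coefficient is $u$. By (a), the relation for $g$ shows that in $\cC_n/(u)$, the element $\delta_n$ is killed by a monic polynomial of degree less than $\dim V_0$. Since $\cC_n/(\delta_n)=\cC_{n-1}/(J\lambda_n)$, the inequality follows.
\end{proof}

Let $\cP$ be a square matrix over $\bF_2[\theta]$ with non-zero determinant. Write its Smith form as $\cP=G\diag(\mu_1,\mu_2,\dots)\,G'$ with $\mu_{j+1}\mid\mu_j$, and put
\[
\ex_j(\cP)=\sum_{i>j}\deg\mu_i .
\]
This is the degree of the greatest common divisor of the minors obtained by deleting $j$ rows and $j$ columns. It is also the least codimension of a submodule of the cokernel with $j$ generators.

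\begin{lemma}\label{lem:smith}
Let $\cP'$ be obtained by bordering $\cP$ with a column $Gy$, a row $zG'$ and a zero corner. Suppose $\det\cP'\ne0$. Then for $j\ge1$,
\[
\ex_j(\cP')\le\ex_{j+1}(\cP)+\deg\gcd(\mu_j,y_j)+\deg\gcd(\mu_{j+1},z_{j+1}).
\]
\end{lemma}
\begin{proof}
We may assume $G=G'=1$. Delete the first $j-1$ rows and columns. Then delete either row $j+1$ or the last row, and either column $j$ or the last column. The four minors are $\prod_{i>j+1}\mu_i$ times $y_jz_{j+1}$, $\mu_jz_{j+1}$, $y_j\mu_{j+1}$ and $\mu_j\mu_{j+1}$. These four factors generate the ideal $(\mu_j,y_j)(\mu_{j+1},z_{j+1})$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:primes}]
Fix $\pi_1,\dots,\pi_i$ with $\det\cP_i\ne0$, and fix a Smith form of $\cP_i$. The matrix $\cP_{i+1}$ is a bordering of $\cP_i$, and the vectors $y$ and $z$ of Lemma~\ref{lem:smith} depend linearly on $\lambda_{i+1}$. We claim that for each $j$ and each fixed $\epsilon'>0$,
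\begin{equation}\label{eq:gcd}
\Pr\bigl(\deg\gcd(\mu_j,y_j)\ge\epsilon'N\bigr)\to0,\qquad
\Pr\bigl(\deg\gcd(\mu_j,z_j)\ge\epsilon'N\bigr)\to0,
\end{equation}
uniformly in $\pi_1,\dots,\pi_i$.

The entries of $\cP_i$ have degree at most one. So $\cP_i$ extends to an injection $\cO(-1)^{N+i}\to\cO^{N+i}$ on the projective $\theta$-line, with cokernel of finite length. Since $H^1(\cO(-1))=0$, the constant vectors $V\oplus\bF_2^i$ surject onto $\cC_i$. Hence the map $\lambda_{i+1}\mapsto y_j\bmod\mu_j$ has a cokernel of dimension at most $i+\dim\ker J=o(N)$.

By \eqref{eq:bias}, a given divisor of $\mu_j$ of degree at least $\epsilon'N$ therefore divides $y_j$ with probability at most $2^{-\epsilon'N+o(N)}+2^{-\beta N/5}$. A non-zero polynomial of degree at most $N$ over $\bF_2$ has $2^{o(N)}$ divisors. This proves the first half of \eqref{eq:gcd}. The second follows in the same way from the transpose of $\cP_i$.

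Take $\epsilon'=\epsilon/4n$. By Lemma~\ref{lem:event} and \eqref{eq:gcd}, with probability bounded below, conditions (a)--(c) hold and all these greatest common divisors, for $2\le i<n$ and $j\le n$, have degree less than $\epsilon'N$. Assume this.

The quotient of $\cC_{n-1}$ by the summands $\bF_2[\theta]/(\mu_j)$ with $j\ge2$ is $\bF_2[\theta]/(\mu_1)$. Therefore
\[
\dim\cC_{n-1}/(J\lambda_n)\le\ex_1(\cP_{n-1})+\epsilon'N.
\]
By Lemma~\ref{lem:regular}, we can apply Lemma~\ref{lem:smith} to $\cP_{n-2},\dots,\cP_2$ in turn. This gives
\[
\ex_1(\cP_{n-1})\le\ex_{n-2}(\cP_2)+2(n-3)\epsilon'N .
\]
Every minor of $\cP_0=\theta-M$ is a minor of $\cP_2$. So $\ex_{n-2}(\cP_2)\le\ex_{n-4}(\cP_0)$, which is at most $\epsilon N$ by Proposition~\ref{prop:band}(2). Altogether $\dim\cC_{n-1}/(J\lambda_n)\le\frac32\epsilon N$, and the theorem follows from Lemma~\ref{lem:regular}.
\end{proof}

\section{Proof of the main theorem}\label{sec:proof}

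\begin{proof}[Proof of Theorem~\ref{thm:main}]
Fix $\delta'$ with $\delta<\delta'<\frac12$, and $\epsilon>0$ with $(1-2\epsilon)\delta'>\delta$. Let $n$ be as in Theorem~\ref{thm:primes}. Since $\log3/\log5$ is irrational, the ratio of consecutive integers of the form $3^a5^b$ tends to $1$. So we can choose such an integer $m$ with $2m=(\delta'+o(1))r$.

Write $r-\deg P_m=r_1+\dots+r_n$ with parts that differ by at most one. The sum is $(1-2\delta'+o(1))r$, so Theorem~\ref{thm:primes} applies. It gives $q^{(1-2\delta'+o(1))r}$ non-degenerate sequences $S$ with
\[
2^{\dep(P_m,S)}\ge2^{(1-2\epsilon)N}=q^{(1-2\epsilon)2m}\ge q^{\delta r}.
\]
Each gives a squarefree level $\fn=P_m\pi_1\cdots\pi_n$ of degree $r$, and each level arises at most $n!$ times.

By Proposition~\ref{prop:existence}, there is a pair $(f,\fp)$ of type $Q_m$ and level $\fn$. By Theorem~\ref{thm:ram}, the ramification index of $\fp$ is at least $|\fn|^\delta$. By Lemma~\ref{lem:simple}, the factor $A_f$ of $J_0(\fn)$ is absolutely simple. Letting $\delta'$ tend to $\delta$ gives the stated number of levels.
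\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:curves}]
Fix a finite separable map $Y\to\bP^1$, and pull back the local systems of Theorem~\ref{thm:main} with $\delta=\frac14$. The preimage $\Delta$ of the bad places has degree comparable to $r$. The monodromy group contains $\mathrm{SL}_2$, so the pullback is geometrically irreducible. By Lemma~\ref{lem:simple} and Chebotarev's theorem, distinct embeddings of $K_f$ give distinct systems of Frobenius traces on $Y\setminus\Delta$. So the trace field is still $K_f$, which has degree at least $q^{r/4}$.
\end{proof}

\end{document}
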